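\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{fullpage}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cC}{\mathcal C}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}

\title{Boolean threshold functions and the Kalai--Linial--Odlyzko conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

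\begin{document}

\begin{abstract}
By how much does the number $T_n$ of Boolean threshold functions fall short of its classical upper bound? How likely is the span of random vertices of the cube to contain a further vertex? We answer both questions. For $v_1,\ldots,v_r$ independent and uniform in $\{-1,1\}^n$, and uniformly in $r\le n-1$, we prove that
\[
\PP\bigl\{\langle v_1,\ldots,v_r\rangle\cap\{-1,1\}^n\ne\{\pm v_1,\ldots,\pm v_r\}\bigr\}
=4\binom r3\Bigl(\frac34\Bigr)^n+O\bigl(n^5(5/8)^n\bigr).
\]
This is the Kalai--Linial--Odlyzko conjecture in its full form. We also prove that
\[
T_n=2\binom{2^n-1}{n}\Bigl(1-\binom n3\Bigl(\frac34\Bigr)^{n+1}+O\bigl(n^5(5/8)^n\bigr)\Bigr).
\]
In both problems the best previous error term, due to Xie, was $O(n^{-A})$ for every fixed $A$. Both formulas extend to asymptotic expansions with error $O(\beta^n)$ for every $\beta>1/2$. As consequences, we find the first correction to the capacity of a threshold neuron and to the average specification number. The main tool is a structure theorem for null vectors of a random sign matrix modulo one, which treats all moduli at once.
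\end{abstract}

\maketitle

\section{Introduction}

\subsection{Boolean threshold functions}
Let $T_n$ be the number of \emph{Boolean threshold functions} of $n$ variables, that is, of maps $f:\{-1,1\}^n\to\{-1,1\}$ of the form
\[
f(x)=\sgn(a_0+a_1x_1+\cdots+a_nx_n)
\]
with real coefficients. Counting regions of a hyperplane arrangement gives the classical bound $T_n\le2\sum_{j\le n}\binom{2^n-1}{j}$; see Cover~\cite{Cover}. Zuev~\cite{Zuev} proved that $\log_2T_n\sim n^2$, and Kahn, Koml\'os, and Szemer\'edi~\cite{KKS} determined $T_n$ within a factor $2^{O(n)}$. Irmatov~\cite{Irmatov} announced that the classical bound is asymptotically exact, by an argument in which unresolved issues have been reported (see~\cite{Xie}). Xie~\cite{Xie} recently proved
\begin{equation}\label{eq:xie}
T_n=2\binom{2^n-1}{n}\bigl(1+O_A(n^{-A})\bigr)\qquad\text{for every fixed }A>0.
\end{equation}
We determine the error in~\eqref{eq:xie}. It is exponentially small, and it has an asymptotic expansion whose bases belong to the set
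\[
\Lambda=\Bigl\{\frac12+2^{-j}:j\ge2\Bigr\}\cup\Bigl\{\frac{35}{64}\Bigr\}
=\Bigl\{\frac34,\frac58,\frac9{16},\frac{35}{64},\frac{17}{32},\ldots\Bigr\}.
\]

\begin{theorem}[Counting Boolean threshold functions]\label{thm:count}
There are polynomials $P_\lambda$, $\lambda\in\Lambda$, with rational coefficients such that, for every fixed $\beta>1/2$,
\begin{equation}\label{eq:count}
T_n=2\binom{2^n-1}{n}\Bigl(1-\sum_{\lambda\in\Lambda,\ \lambda\ge\beta}P_\lambda(n)\lambda^{n+1}+O_\beta(\beta^n)\Bigr).
\end{equation}
The first two are
\[
P_{3/4}(n)=\binom n3,\qquad P_{5/8}(n)=\frac83\binom n5-4\binom n4.
\]
\end{theorem}

Each $P_\lambda$ is given by the finite sum~\eqref{eq:P}. As in~\cite{Zuev,KKS,Xie}, the count rests on a statement about spans of random sign vectors, to which we turn in Section~\ref{sec:intro-span}.

\subsection{Capacity of a threshold neuron}
In the terminology of Baldi and Vershynin~\cite{BV}, a threshold neuron with $n$ binary inputs has a \emph{capacity} of $\log_2T_n$ bits. Formula~\eqref{eq:xie} gives this quantity up to $O_A(n^{-A})$. Theorem~\ref{thm:count} supplies the next term.

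\begin{corollary}[Capacity of a threshold neuron]\label{cor:capacity}
We have
\[
\log_2T_n=n^2-\log_2(n!)+1-\frac1{\ln2}\binom n3\Bigl(\frac34\Bigr)^{n+1}+O\bigl(n^5(5/8)^n\bigr).
\]
\end{corollary}

\subsection{Spans of random sign vectors}\label{sec:intro-span}
Let $v_1,\ldots,v_r$ be independent and uniform in $\{-1,1\}^n$. Call a sign vector in their span \emph{additional} if it is none of the $\pm v_i$, and let $p_{n,r}$ be the probability that an additional vector exists. The simplest source of such vectors is a sum $v_i\pm v_j\pm v_k$, which is a sign vector with probability $(3/4)^n$. Odlyzko~\cite{Odlyzko} proved that this source dominates, so that
\begin{equation}\label{eq:klo}
p_{n,r}=(1+o(1))\,4\binom r3\Bigl(\frac34\Bigr)^n,
\end{equation}
when $3\le r\le n-10n/\log n$. The range was extended to $r\le n-C$, for an absolute constant $C$, in~\cite[Corollary~4(b)]{KKS}. The Kalai--Linial--Odlyzko conjecture asserts that~\eqref{eq:klo} holds up to $r=n-1$. No larger range is possible, since $n$ random sign vectors usually span $\R^n$. Irmatov~\cite{IrmatovSpans} announced a proof, which according to~\cite{Xie} is incomplete; we do not use it. Xie~\cite{Xie} showed that $p_{n,n-1}=O_A(n^{-A})$, which locates the transition but leaves~\eqref{eq:klo} open. We prove the conjecture together with its lower-order terms.

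\begin{theorem}[Span of random sign vectors]\label{thm:span}
There are polynomials $Q_\lambda$, $\lambda\in\Lambda$, such that, for every fixed $\beta>1/2$ and uniformly in $1\le r\le n-1$,
\begin{equation}\label{eq:span}
p_{n,r}=\sum_{\lambda\in\Lambda,\ \lambda\ge\beta}Q_\lambda(r)\lambda^n+O_\beta(\beta^n).
\end{equation}
The first two are
\[
Q_{3/4}(r)=4\binom r3,\qquad Q_{5/8}(r)=16\binom r5-48\binom r4.
\]
Moreover, outside an event of probability $O(n^5(5/8)^n)$, the $v_i$ are linearly independent and their span contains either no additional vector or exactly one pair, of the form $\pm(v_i\pm v_j\pm v_k)$.
\end{theorem}

When the $v_i$ are linearly independent, the \emph{length} of $\sum c_iv_i$ is the number of nonzero $c_i$. Vectors of bounded length can be counted by inclusion--exclusion. The substance of Theorems~\ref{thm:count} and~\ref{thm:span} is therefore the following estimate.

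\begin{theorem}[Long combinations]\label{thm:long}
Uniformly in $1\le r\le n-1$, the probability that $v_1,\ldots,v_r$ are linearly dependent, or that their span contains a sign vector of length at least $8$, is at most $(1/2+o(1))^n$.
\end{theorem}

\begin{remark}
Both constants are optimal. The sum $v_1+\cdots+v_7$ is a sign vector with probability $(35/64)^n$. For $r=n-1$, all the $v_i$ lie in the hyperplane $x_1=x_2$ with probability $2^{1-n}$. They are then either dependent or span $2^{n-1}$ sign vectors, of which only $O(n^7)$ have length at most $7$. Our expansions do not determine the terms of size $2^{-n+o(n)}$.
\end{remark}

The proof of Theorem~\ref{thm:long} starts from Xie's reduction~\cite[Proposition~1]{Xie}: after a weighted symmetrization, a long combination produces a null vector of the matrix $(v_1,\ldots,v_{n-1})$ modulo an exponentially large integer. In~\cite{Xie} the small, intermediate, and large prime factors of this integer are treated separately, each with a polynomial error. We replace that analysis by Theorem~\ref{thm:torus} below, which makes no reference to a modulus. It leads to an exponential bound, Proposition~\ref{prop:torsion}.

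\subsection{Memory retrieval}
In the model of Kanter and Sompolinsky~\cite{KS}, the energy of a state $x\in\{-1,1\}^n$ is $-\frac12x\cdot Px$, where $P$ is the orthogonal projection onto the span of the stored patterns. The ground states are thus the sign vectors in this span, and the additional ones are false memories. Xie~\cite{Xie} showed that $n-1$ random patterns typically create none. Theorem~\ref{thm:span} immediately gives their frequency and their form.

\begin{corollary}[False ground states]
Let $3\le r\le n-1$ independent uniform patterns be stored. A false ground state exists with probability $(4+o(1))\binom r3(3/4)^n$. Given that one exists, with probability $1-O(n^5(5/6)^n)$ it is unique up to sign and is a signed sum of three patterns.
\end{corollary}

\subsection{Specification numbers}
The \emph{specification number} of a threshold function is the least number of its values that determine it among all threshold functions. Let $\sigma_n$ be its average over the $T_n$ functions. Anthony~\cite{Anthony} proved $n+1\le\sigma_n\le2n$, and Xie~\cite{Xie} proved $2n-\sigma_n=O_A(n^{-A})$. We find the asymptotics of this difference.

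\begin{theorem}[Average specification number]\label{thm:spec}
We have
\[
\sigma_n=2n-2\binom n3\Bigl(\frac34\Bigr)^{n+1}+O\bigl(n^6(5/8)^n\bigr).
\]
\end{theorem}

\subsection{Null vectors modulo one}
Let $\T=\R/\Z$. For an integer matrix $A$ with $N$ columns and for $x\in\T^N$, put
\[
\ker_\T A=\{y\in\T^N:Ay=0\},\qquad \rho(x)=\PP\{X\cdot x=0\text{ in }\T\},
\]
where $X$ is a uniform sign vector. The group $\ker_\T A$ contains the image of every real null vector, and it contains $a/q$ whenever $Aa\equiv0\pmod q$. There are two evident reasons for $\rho(x)$ to be large: $x$ may have small order, or few nonzero coordinates. In the kernel of a random sign matrix, a combination of these is the only reason.

\begin{theorem}[Null vectors modulo one]\label{thm:torus}
For every $0<\eps<1$ there is $c>0$ such that the following holds for all large $N$. Let $A$ be a uniform $N\times N$ sign matrix. With probability at least $1-N^{-cN}$, for every $x\in\ker_\T A$ with $\rho(x)\ge2^{-(1-\eps)N}$ there is an integer $1\le t\le N/\rho(x)$ such that $tx$ has at most $\sqrt N$ nonzero coordinates.
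\end{theorem}

The proof uses Tikhomirov's inversion of randomness~\cite{Tik}, including his choice of a critical scale for each vector. The exceptional vectors are measured through a high moment of a Fourier sum. For real vectors, this method was developed by Hu, Song, and Wu~\cite{HSW} in their proof of the singularity conjecture, and was also used by Gong~\cite{Gong}; Lemma~\ref{lem:moment} is a simple variant. The new difficulty is that the torus is larger than the unit ball by a factor of about $N^{N/2}$, so a direct volume count gains nothing. We apply the count twice. The first application produces a multiple of $x$ that is short on a block of coordinates. The second exploits this shortness, and a packing argument then shows that the whole cyclic group generated by a further multiple stays near the origin.

\section{Proofs}
Sections~\ref{sec:span}--\ref{sec:spec} deduce the counting results from Theorem~\ref{thm:long}. Section~\ref{sec:torus} proves Theorem~\ref{thm:torus}, and Section~\ref{sec:long} uses it to prove Theorem~\ref{thm:long}. Throughout, $X$ is a uniform sign vector of the appropriate dimension, $\supp$ denotes the set of nonzero coordinates, and $\log$ is the natural logarithm.

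\subsection{Proof of Theorem~\ref{thm:span}}\label{sec:span}
If a real vector $c$ has $k$ nonzero coordinates, the Erd\H os--Littlewood--Offord inequality~\cite{Erdos}, applied to $(c,1)$, gives
\begin{equation}\label{eq:lo}
\PP\{c\cdot X=\pm1\}\le\gamma_k:=2^{-k}\binom{k+1}{\lfloor(k+1)/2\rfloor}.
\end{equation}
The sequence $\gamma_k$ is nonincreasing, with $\gamma_2=\gamma_3=3/4$, $\gamma_4=\gamma_5=5/8$, $\gamma_6=\gamma_7=35/64$, and $\gamma_8=63/128$.

Let $\cC_r$ be the set of $c\in\Q^r$, taken up to sign, such that $2\le|\supp c|\le7$ and the nonzero coordinates of $c$ form a vector $A^{-1}z$, with $A$ a nonsingular sign matrix and $z$ a sign vector. These coordinates belong to a fixed finite set, so $|\cC_r|=O(r^7)$. Put $V=(v_1,\ldots,v_r)$, and let $\cE_c$ be the event that $Vc$ is a sign vector. Any $k$ independent columns have a nonsingular $k\times k$ submatrix. Hence, when $V$ has rank $r$, the pairs of additional vectors of length at most $7$ correspond bijectively to the $c\in\cC_r$ for which $\cE_c$ occurs.

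Let $\Sigma(c)=\{x\in\{-1,1\}^r:c\cdot x=\pm1\}$. The \emph{rate} $\lambda(\cF)$ of a nonempty family $\cF\subset\cC_r$ is the density of $\bigcap_{c\in\cF}\Sigma(c)$ in the cube. Since the rows of $V$ are independent,
\begin{equation}\label{eq:rate}
\PP\Bigl(\bigcap_{c\in\cF}\cE_c\Bigr)=\lambda(\cF)^n.
\end{equation}
Call $c$ a \emph{triple} or a \emph{quintuple} if it has three or five nonzero coordinates, all equal to $\pm1$. These belong to $\cC_r$, because $\Sigma(c)$ spans $\R^r$. Two triples are \emph{adjacent} if their supports share exactly two coordinates, on which the triples agree up to a common sign.

\begin{lemma}[Rates]\label{lem:rates}
\leavevmode
\begin{enumerate}
\item Every rate larger than $1/2$ belongs to $\Lambda$.
\item For every $\beta>1/2$ there is $m$, independent of $r$, such that $|\cF|\ge m$ implies $\lambda(\cF)<\beta$.
\item The families of rate at least $5/8$ are the single triples, of rate $3/4$, and the single quintuples and pairs of adjacent triples, of rate $5/8$.
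\end{enumerate}
\end{lemma}

\begin{proof}
(1) Groenland and Johnston~\cite[Theorem~1]{GJ} proved the following. If a linear subspace of dimension $k\ge6$ contains more than $2^{k-1}$ points with $0/1$ coordinates, then their number is $2^{k-1}+2^i$ for some $0\le i<k$, or $35\cdot2^{k-6}$. Adding unused coordinates, assume $r\ge6$. The graph of $x\mapsto(c\cdot x)_{c\in\cF}$ has dimension $r$ and contains $\lambda(\cF)2^r$ sign vectors. Map the sign cube affinely onto the $0/1$ cube, sending one of these vectors to the origin. The quoted theorem and the bound $\lambda(\cF)\le3/4$ give the claim.

(2) Each support carries boundedly many members of $\cC_r$. By the sunflower lemma~\cite{ER} and the pigeonhole principle, a sufficiently large family therefore contains $h$ vectors whose supports consist of a common core and disjoint nonempty petals, and which agree on the core. Here $h$ is as large as we wish. Condition on the coordinates of $X$ in the core. The $h$ events $c\cdot X=\pm1$ become independent, and each has probability either $1$ or at most $1-2^{-7}$. Probability $1$ requires that the petal be a single coordinate and that the sum over the core vanish. In that case the core is nonempty, and its sum vanishes with probability at most $1/2$. Thus $\lambda(\cF)\le1/2+(1-2^{-7})^h$.

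(3) Suppose first that $\{c\}$ has rate at least $5/8$, and let $k=|\supp c|$. Then $k\le5$ by~\eqref{eq:lo}. Also $k\ne2$, since $|c_i+c_j|\ne|c_i-c_j|$ for nonzero $c_i,c_j$. For $k=3$ the rate is a multiple of $1/4$. So equality holds in~\eqref{eq:lo} in every case. Consider the $k+1$ weights $1$ and $|c_i|$, $i\in\supp c$. By the equality case of Sperner's theorem, the subsets carrying half the total weight form a full middle layer. This layer is closed under complementation, so $k$ is odd. Exchanging two elements shows that all weights are equal. Thus $c$ is a triple or a quintuple.

Now let $\cF$ have rate at least $5/8$ and at least two members. If it contains a quintuple $c$, then $\Sigma(c)\subset\Sigma(c')$ for every $c'\in\cF$. This fails for a triple $c'$, because any three coordinates can be prescribed within $\Sigma(c)$. For a quintuple $c'$ it gives $\Sigma(c)=\Sigma(c')$, and then $c'=\pm c$, because the mean of $x_ix_j$ over $\Sigma(c)$ is $-c_ic_j/5$ for $i\ne j$. Hence $\cF$ consists of triples.

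For a triple $c$, the complement of $\Sigma(c)$ consists of the $x$ that equal $\pm c$ on $\supp c$. It follows that two distinct triples have rate $5/8$ if they are adjacent, $9/16$ if their supports share at most one coordinate, and $1/2$ otherwise. Up to symmetry, an adjacent pair is $e_1+e_2+e_3$, $e_1+e_2+e_4$. A third member $c$ would satisfy $\Sigma(c)\supset\{x_1=-x_2\}$. Thus $c=\pm(e_1+e_2\pm e_j)$, with $j\ge5$ by adjacency, and the three vectors would have rate $9/16$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:span}]
By Theorem~\ref{thm:long}, $p_{n,r}=\PP(\bigcup_c\cE_c)+O_\beta(\beta^n)$. For $\lambda\in\Lambda$, define
\begin{equation}\label{eq:Q}
Q_\lambda(r)=\sum_{\cF\subset\cC_r,\ \lambda(\cF)=\lambda}(-1)^{|\cF|-1}.
\end{equation}
The families in this sum have bounded size by Lemma~\ref{lem:rates}(2). Grouping them by the union of their supports writes $Q_\lambda(r)$ as a fixed linear combination of finitely many $\binom rk$, so $Q_\lambda$ is a polynomial.

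Take $m$ from Lemma~\ref{lem:rates}(2). By~\eqref{eq:rate} and the Bonferroni inequalities,
\begin{equation}\label{eq:bonferroni}
\Bigl|\PP\Bigl(\bigcup_c\cE_c\Bigr)-\sum_{1\le|\cF|<m}(-1)^{|\cF|-1}\lambda(\cF)^n\Bigr|
\le\sum_{|\cF|=m}\lambda(\cF)^n.
\end{equation}
There are $O_\beta(n^{7m})$ families here, and their rates are multiples of $2^{-7m}$. Those of rate less than $\beta$ therefore contribute $O_\beta(\beta^n)$, which proves~\eqref{eq:span}. There are $4\binom r3$ triples, $16\binom r5$ quintuples, and $8\binom r2\binom{r-2}2=48\binom r4$ adjacent pairs. This gives $Q_{3/4}$ and $Q_{5/8}$.

For the last assertion, sum~\eqref{eq:rate} over all families of size two and all single vectors other than triples. By Lemma~\ref{lem:rates}, $O(n^5)$ of these have rate $5/8$, and the remaining $O(n^{14})$ have rate at most $9/16$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:count}}
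Let $E$ be a finite ordered family of nonzero vectors spanning $\R^d$. A \emph{flat} is the set of members of $E$ in a linear subspace. An independent set $S\subset E$ is \emph{unbroken} if no $e\in E\setminus S$ in its span precedes all the members of $S$ that occur in the expansion of $e$. Equivalently, $S$ contains no broken circuit. We use the theorems of Whitney, Rota, and Zaslavsky in the following form.

\begin{lemma}[Regions and broken circuits; {\cite[Lectures~2--4]{Stanley}}]\label{lem:nbc}
The number $\mu(F)$ of unbroken bases of a flat $F$ does not depend on the order. The arrangement $\{e^\perp:e\in E\}$ has $\operatorname{reg}(E)=\sum_F\mu(F)$ regions, and $\sum_F(-1)^{\rank F}\mu(F)=0$. Consequently,
\[
\operatorname{reg}(E)=2\sum_{\rank F=d-1}\mu(F)+O\Bigl(\sum_{k\le d-3}\binom{|E|}k\Bigr).
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:count}]
Put $E_n=\{1\}\times\{-1,1\}^n$ and $W=2^{n^2}/n!$. Threshold functions correspond to regions of the arrangement of $E_n$, so
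\begin{equation}\label{eq:flats}
T_n=2\sum_{\rank F=n}\mu(F)+O(n^24^{-n}W).
\end{equation}
Let $v_1,\ldots,v_n$ be independent uniform sign vectors in dimension $n+1$. Identifying opposite vectors makes them independent uniform points of $E_n$. Order $E_n$ uniformly at random. The probability that the $v_i$ are distinct and form an unbroken set is $W^{-1}\sum_{\rank F=n}\mu(F)$.

Take independent uniform labels $\omega_i\in[0,1]$ for $i\le n$ and $\omega_c\in[0,1]$ for $c\in\cC_n$, independently of the $v_i$. Let $\mathcal O_c$ be the event that $\omega_c<\omega_i$ for all $i\in\supp c$, and put $\pi(\cF)=\PP(\bigcap_{c\in\cF}\mathcal O_c)\in\Q$. Fix $v_1,\ldots,v_n$ outside the exceptional event of Theorem~\ref{thm:long}. The points of $E_n$ in their span are indexed by the $i\le n$ and the $c$ for which $\cE_c$ occurs, and the labels order these points uniformly. Therefore
\[
W^{-1}\sum_{\rank F=n}\mu(F)=1-\PP\Bigl(\bigcup_c(\cE_c\cap\mathcal O_c)\Bigr)+O_\beta(\beta^n).
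\]
The events $\cE_c\cap\mathcal O_c$, $c\in\cF$, occur together with probability $\pi(\cF)\lambda(\cF)^{n+1}$. Define
\begin{equation}\label{eq:P}
P_\lambda(n)=\sum_{\cF\subset\cC_n,\ \lambda(\cF)=\lambda}(-1)^{|\cF|-1}\pi(\cF).
\end{equation}
The argument for~\eqref{eq:Q} and~\eqref{eq:bonferroni} shows that $P_\lambda$ is a polynomial and that
\begin{equation}\label{eq:countW}
T_n=2W\Bigl(1-\sum_{\lambda\ge\beta}P_\lambda(n)\lambda^{n+1}+O_\beta(\beta^n)\Bigr).
\end{equation}
Since $W=\binom{2^n-1}n(1+O(n^22^{-n}))$, this proves~\eqref{eq:count}.

A triple has $\pi=1/4$ and a quintuple has $\pi=1/6$. For an adjacent pair $c,c'$, the least of the six labels involved must be $\omega_c$ or $\omega_{c'}$, and the other of these must be the least of its own four. So $\pi=\frac26\cdot\frac14=\frac1{12}$. Multiplying the counts $4\binom n3$, $16\binom n5$, and $48\binom n4$ by these weights gives $P_{3/4}$ and $P_{5/8}$.
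\end{proof}

\subsection{Proof of Corollary~\ref{cor:capacity}}
Take binary logarithms in~\eqref{eq:countW} with $\beta=5/8$, and use $\log_2(1-s)=-s/\ln2+O(s^2)$. The quadratic term is $O(n^6(9/16)^n)$, which is absorbed by the stated error.\qed

\subsection{Proof of Theorem~\ref{thm:spec}}\label{sec:spec}
For $e\in F\subset E_n$, write $F/e$ for the family obtained by projecting $F\setminus\{e\}$ onto $e^\perp$. The specification number of a function is the number of facets of its region, and counting facets gives~\cite[Theorem~3.3 and Lemma~5.1]{Anthony}
\[
\sigma_nT_n=2\sum_{e\in E_n}\operatorname{reg}(E_n/e).
\]
The flats of rank $n-1$ of $E_n/e$ are the $F/e$, where $F\ni e$ is a flat of rank $n$. Lemma~\ref{lem:nbc} and~\eqref{eq:flats} therefore yield
\begin{equation}\label{eq:defect}
(2n-\sigma_n)T_n=4\sum_{\rank F=n}\delta(F)+O(n^34^{-n}W),\qquad
\delta(F)=n\mu(F)-\sum_{e\in F}\mu(F/e).
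\end{equation}
Let $b(F)$ be the number of bases of $F$. Then $\mu(F)\le b(F)$, and $\mu(F/e)$ is at most the number of bases containing $e$. Hence $|\delta(F)|\le nb(F)$. Moreover, $W^{-1}\sum_F\delta(F)$ is the expectation of $\delta(F)/b(F)$ for the flat spanned by $n$ independent uniform points of $E_n$, with the value $0$ when they are linearly dependent.

If $|F|=n$, then $\delta(F)=0$. Suppose that $|F|=n+1$ and that the unique circuit of $F$ has four elements. Then $b(F)=4$ and $\mu(F)=3$. Also $\mu(F/e)=2$ for $e$ in the circuit, and $\mu(F/e)=3$ for the other $n-3$ points. So $\delta(F)=1$. By Theorem~\ref{thm:span}, this case has probability $4\binom n3(3/4)^{n+1}+O(n^5(5/8)^n)$, and all further cases have total probability $O(n^5(5/8)^n)$. Thus
\[
W^{-1}\sum_{\rank F=n}\delta(F)=\binom n3\Bigl(\frac34\Bigr)^{n+1}+O\bigl(n^6(5/8)^n\bigr).
\]
Insert this in~\eqref{eq:defect} and use $T_n=2W(1+O(n^3(3/4)^n))$.\qed

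\subsection{Proof of Theorem~\ref{thm:torus}}\label{sec:torus}
For a point $x$ of a torus $\T^d$, let $\|x\|$ be the Euclidean distance from a lift of $x$ to $\Z^d$. This function is symmetric and subadditive. We write $\vol$ for the Haar probability measure and $x_I$ for the restriction of $x$ to a set $I$ of coordinates. Note that $\rho(tx)\ge\rho(x)$ for every integer $t$.

\subsubsection{Short multiples}
If $\rho(x)>0$, define the \emph{scale} $L(x)$ as the least $L\in\{1,2,4,\ldots\}$ such that
\[
\PP\{\|X\cdot x\|\le1/L\}\ge64/L.
\]
Then
\begin{equation}\label{eq:scale}
64\le L(x)\le128/\rho(x),\qquad
\PP\{\|X\cdot x\|\le s\}\le128s\quad\text{for }s\ge2/L(x).
\end{equation}
For the second bound, assume $s\le1$, choose a power of two $L'$ with $s\le1/L'<2s$, and observe that $L'<L(x)$.

Put $\varphi(y)=\E e^{2\pi iX\cdot y}=\prod_j\cos(2\pi y_j)$. Since $|\cos\pi s|\le e^{-\|s\|^2}$, we have
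\begin{equation}\label{eq:phi}
|\varphi(y)|\le e^{-\|2y\|^2}.
\end{equation}
Let $L\ge64$ be a power of two. The Fej\'er kernel $\sum_{|t|<L/4}(1-4|t|/L)e^{2\pi its}$ is nonnegative, and it is at least $L/10$ when $\|s\|\le2/L$. Taking its expectation at $s=X\cdot y$ shows that
\begin{equation}\label{eq:fejer}
\PP\{\|X\cdot y\|\le2/L\}\ge\frac{32}L
\quad\Longrightarrow\quad
\sum_{0<|t|<L/4}\Bigl(1-\frac{4|t|}L\Bigr)\varphi(ty)\ge2.
\end{equation}

\begin{lemma}[One short multiple]\label{lem:short}
If $\rho(x)>0$, then $\|tx\|^2\le\log L(x)$ for some integer $1\le t\le L(x)$.
\end{lemma}

\begin{proof}
By~\eqref{eq:fejer} with $L=L(x)$, some $0<t'<L/4$ has $|\varphi(t'x)|\ge1/L$. Take $t=2t'$ and apply~\eqref{eq:phi}.
\end{proof}

The next lemma is a packing argument for level sets, in the spirit of Hal\'asz~\cite{Halasz}.

\begin{lemma}[Short multiples force small support]\label{lem:packing}
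Let $D\ge2$ be an integer, let $s>0$, and put $s_1=16D^2s$. Let $w\in\T^N$ satisfy $\|w\|\le s$. Suppose that, for every $j\ge1$ with $\|jw\|\le s_1$, there is $1\le t\le D$ with $\|tjw\|\le s$. Then $|\supp w|\le20s_1^2$.
\end{lemma}

\begin{proof}
We claim that $\|jw\|\le s_1$ for all $j$. Otherwise, let $U$ be the least positive integer with $\|Uw\|>s_1$. Then $U>D$. Put $S=\{1\le j\le U:\|jw\|\le s\}$. Every $1\le j\le U/D$ has a multiple $tj\in S$ with $t\le D$, and each element of $S$ arises from at most $D$ values of $j$. Hence $|S|\ge\lfloor U/D\rfloor/D\ge U/(2D^2)$.

Consecutive values of $\|jw\|$ differ by at most $s$. So for $0\le k\le4D^2$ there is $0\le j_k\le U$ with $4ks\le\|j_kw\|\le(4k+1)s$. For $j\in j_k+S$ we have $(4k-1)s\le\|jw\|\le(4k+2)s$. The sets $j_k+S$ are therefore disjoint subsets of $[1,2U]$, and $(4D^2+1)|S|\le2U$. This contradiction proves the claim.

If $w_i\ne0$, the mean of $1-\cos(2\pi jw_i)$ over $1\le j\le K$ tends to $1$ as $K\to\infty$. Since $\sum_i(1-\cos(2\pi jw_i))\le2\pi^2\|jw\|^2\le20s_1^2$, the lemma follows.
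\end{proof}

\subsubsection{Volume estimates}
For the rest of Section~\ref{sec:torus}, $N$ is large, $\ell=\log N$, and the constants $c,C>0$ may depend on $\eps$. The letter $L$ denotes a power of two with $64\le L\le2^{7+(1-\eps)N}$. Put
\[
\cB_L=\bigl\{y\in\T^N:\ 32/L\le\PP\{\|X\cdot y\|\le2/L\}\le2^{11}/L\bigr\}.
\]

\begin{lemma}[Inversion of randomness]\label{lem:inversion}
Let $S\subset\T^N$ consist of points of scale $L$, and let $\Omega$ be a Borel set containing every point within distance $1/L$ of a point of $S$. Then
\[
\PP\{S\cap\ker_\T A\ne\emptyset\}\le(C\ell\sqrt N)^N\vol(\Omega\cap\cB_L).
\]
\end{lemma}

\begin{proof}
Let $\Omega_A$ be the set of $y\in\Omega\cap\cB_L$ such that $\|X_i\cdot y\|\le2/L$ for every row $X_i$ of $A$. By Fubini's theorem and the independence of the rows,
\begin{equation}\label{eq:fubini}
\E\vol(\Omega_A)\le(2^{11}/L)^N\vol(\Omega\cap\cB_L).
\end{equation}
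Now fix $A$ and suppose that $x\in S\cap\ker_\T A$. Put $\eta=1/(L\ell\sqrt N)$, let $h$ be uniform in $[-\eta,\eta]^N$, and set $y=x+h$. Then $y\in\Omega$. The law of $Z=X\cdot h$ is the same for every value of $X$, so $Z$ is independent of $X$. We have $\E|Z|\le1/L$, and Hoeffding's inequality gives $\PP\{|Z|>1/L\}\le2e^{-\ell^2/2}=o(1/N)$.

Thus, with probability $1-o(1)$ over $h$, the inequality $|X\cdot h|\le1/L$ holds for every row of $A$ and, by Markov's inequality, for at least half of the sign vectors with $\|X\cdot x\|\le1/L$. This gives the row conditions for $y$ and the lower bound in the definition of $\cB_L$. For the upper bound, \eqref{eq:scale} and the independence of $Z$ and $X$ give
\[
\E_h\PP_X\{\|X\cdot y\|\le2/L\}\le\PP\{\|X\cdot x\|\le2/L+|Z|\}\le384/L.
\]
So the upper bound fails with probability at most $3/16$. Altogether, $y\in\Omega_A$ with probability at least $1/2$, that is, $\vol(\Omega_A)\ge(2\eta)^N/2$. Markov's inequality and~\eqref{eq:fubini} complete the proof.
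\end{proof}

\begin{lemma}[A moment bound]\label{lem:moment}
If $I\subset[N]$ and $|I|\le\eps N/4$, then
\[
\vol\{y\in\cB_L:\ \|ty_I\|>\ell\text{ for all }1\le t\le L\}\le e^{-cN\ell^2}.
\]
\end{lemma}

\begin{proof}
Fix $y_I$ with the stated property. Let $z\in\T^d$, $d=N-|I|$, denote the other coordinates. The sum in~\eqref{eq:fejer} is a real function
\[
G(z)=\sum_{0<|t|<L/4}g_t\varphi(tz),\qquad g_t=(1-4|t|/L)\varphi(ty_I),
\]
and $|g_t|\le e^{-\ell^2}$ by~\eqref{eq:phi}. Put $k=2\lfloor\eps N/8\rfloor$, so that $L\le2^{d-k}$. Let $Y_1,\ldots,Y_k$ be independent uniform sign vectors in $\R^d$, and let $\nu=k-\rank(Y_1,\ldots,Y_k)$. By orthogonality of characters,
\[
\int_{\T^d}G^k=\sum_{t_1,\ldots,t_k}g_{t_1}\cdots g_{t_k}\,\PP\Bigl\{\sum_jt_jY_j=0\Bigr\}\le e^{-k\ell^2}\,\E L^\nu.
\]
The inequality holds because the linear relations among the $Y_j$ are determined by $\nu$ of their coordinates, and each $t_j$ takes at most $L$ values.

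In the same way, a subspace of dimension at most $k$ contains at most $2^k$ sign vectors. So each $Y_j$ lies in the span of its predecessors with conditional probability at most $2^{k-d}$. As $\nu$ counts these events, $\E L^\nu\le(1+L2^{k-d})^k\le2^k$. Since $k$ is even, $\vol\{z:G(z)\ge2\}\le e^{-k\ell^2}$. Now apply~\eqref{eq:fejer} and integrate over $y_I$.
\end{proof}

Partition $[N]$ into $B=\lceil8/\eps\rceil$ blocks whose sizes differ by at most one. Each size lies between $cN$ and $\eps N/4$. Let $I$ be the first block, and put $J=\lceil N^{1/20}\rceil$. Call $x$ \emph{rich} if $x\in\ker_\T A$ and $\rho(x)\ge2^{-(1-\eps)N}$. Multiples of a rich vector are rich, and by~\eqref{eq:scale} the scale of a rich vector is one of the $O(N)$ permitted values of $L$.

\begin{lemma}[Short multiples on a block]\label{lem:block}
With probability at least $1-N^{-cN}$, every rich $x$ has the following properties.
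\begin{enumerate}
\item[(a)] $\|tx_I\|\le2\ell$ for some $1\le t\le L(x)$.
\item[(b)] If $\|x_I\|\le N^{2/5}$, then $\|tx_I\|>2\ell$ for all $J\le t\le L(x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
It suffices to treat one value $L$ of the scale. If $x$ violates (a) and $\|y-x\|\le1/L$, then $\|ty_I\|>\ell$ for all $1\le t\le L$. By Lemmas~\ref{lem:inversion} and~\ref{lem:moment}, such an $x$ exists with probability at most $(C\ell\sqrt N)^Ne^{-cN\ell^2}\le N^{-N}$.

For (b), apply Lemma~\ref{lem:inversion} with
\[
\Omega=\{y:\ \|y_I\|\le2N^{2/5},\ \text{and }\|ty_I\|\le3\ell\text{ for some }J\le t\le L\}.
\]
In dimension $cN\le m\le N$, a Euclidean ball of radius $s$ has volume at most $(Cs/\sqrt N)^m$ and contains at most $(C(1+s/\sqrt N))^m$ integer points. Fix $t$, and lift $y_I$ to a real vector of norm at most $2N^{2/5}$. Then $ty_I$ is within $3\ell$ of an integer point of norm at most $3tN^{2/5}$. The measure of these $y_I$ is therefore at most
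\[
\bigl(C(1+tN^{-1/10})\bigr)^{|I|}\Bigl(\frac{C\ell}{t\sqrt N}\Bigr)^{|I|}\le\Bigl(\frac{C\ell}{J\sqrt N}\Bigr)^{|I|}.
\]
By Lemma~\ref{lem:moment}, outside a set of measure $Be^{-cN\ell^2}$, every $y\in\cB_L$ has on each other block $I'$ a multiple with $\|t'y_{I'}\|\le\ell$ and $1\le t'\le L$. Multiplication by $t'$ preserves Haar measure, so for fixed $t'$ this condition has measure at most $(C\ell/\sqrt N)^{|I'|}$. There are at most $L^B\le C^N$ choices of all the multipliers. Hence
\[
\vol(\Omega\cap\cB_L)\le Be^{-cN\ell^2}+(C\ell/\sqrt N)^NJ^{-|I|}.
\]
The probability of a violation is at most $N^{-N}+(C\ell^2)^NJ^{-|I|}\le N^{-cN}$.
\end{proof}

\subsubsection{Completion of the proof}
Assume the conclusion of Lemma~\ref{lem:block}. We first show that
\begin{equation}\label{eq:return}
x\text{ rich},\quad\|x_I\|\le N^{1/3}
\quad\Longrightarrow\quad
\|tx\|\le\ell\ \text{ for some }1\le t\le J^2.
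\end{equation}
Property (a) for $Jx$ gives $1\le t'\le L(Jx)$ with $\|t'Jx_I\|\le2\ell$. Since $\|Jx_I\|\le N^{2/5}$, property (b) for $Jx$ forces $t'<J$. Since $t'J\ge J$, property (b) for $x$ forces $L(x)<t'J<J^2$. Lemma~\ref{lem:short} now gives~\eqref{eq:return}.

Let $x$ be any rich vector. Choose $1\le t_1\le L(x)$ with $\|t_1x_I\|\le2\ell$. By~\eqref{eq:return}, there is $1\le t_2\le J^2$ such that $w=t_2t_1x$ satisfies $\|w\|\le\ell$. Apply Lemma~\ref{lem:packing} with $D=J^2$ and $s=\ell$. Its hypothesis follows from~\eqref{eq:return}, because the multiples of $w$ are rich and $s_1=16J^4\ell\le N^{1/3}$. We obtain
\[
|\supp w|\le20(16J^4\ell)^2\le\sqrt N,\qquad t_1t_2\le128J^2/\rho(x)\le N/\rho(x).
\]
This proves Theorem~\ref{thm:torus}.\qed

\subsection{Proof of Theorem~\ref{thm:long}}\label{sec:long}
\subsubsection{Order and concentration}
Write $\ord(x)$ for the order of $x$ in $\T^N$. An integer vector is \emph{primitive} if its coordinates have greatest common divisor one.

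\begin{lemma}[Large order gives small concentration]\label{lem:order}
Let $A$ be a nonsingular $N\times N$ sign matrix, and let $x\in\ker_\T A$. Then $\ord(x)$ divides $\det A$, and the following hold.
\begin{enumerate}
\item For every $0<\kappa<1$ there is $q_0$, depending only on $\kappa$, such that $\ord(x)>q_0$ implies $\rho(x)<\kappa$.
\item If $A$ satisfies the conclusion of Theorem~\ref{thm:torus}, then
\[
\rho(x)\le\max\bigl\{2^{-(1-\eps)N},\ N^{1+\sqrt N}/\ord(x)\bigr\}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Multiplication by the adjugate gives $(\det A)x=0$. If $w\in\ker_\T A$ has $k\ge1$ nonzero coordinates, apply the same observation to a nonsingular $k\times k$ submatrix in the corresponding columns. Hadamard's inequality gives $\ord(w)\le k^{k/2}$. Since $\ord(x)\le t\ord(tx)$, this proves (2).

For (1), suppose $\rho(x)\ge\kappa$, and put $D=\lceil128/\kappa\rceil$ and $s=\sqrt{\log D}$. Every multiple $x'$ of $x$ has scale at most $D$, so Lemma~\ref{lem:short} gives $1\le t\le D$ with $\|tx'\|\le s$. By Lemma~\ref{lem:packing}, some $tx$ with $1\le t\le D$ has at most $20(16D^2s)^2$ nonzero coordinates. Hence $\ord(x)$ is bounded in terms of $\kappa$.
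\end{proof}

\subsubsection{Elements of large order}
Let $R=(v_1,\ldots,v_{n-1})$, a uniform $n\times(n-1)$ sign matrix.

\begin{proposition}[Torsion bound]\label{prop:torsion}
For every fixed $0<b\le1$,
\[
\PP\{\ker_\T R\text{ has an element of order at least }2^{bn}\}\le2^{-bn+o(n)}.
\]
\end{proposition}

We will condition on all but one row of $R$. The next lemma lets us choose a single row that serves for most prime power divisors of the order at once.

\begin{lemma}[Divisibility of the normal vector]\label{lem:normal}
For every $0<\eps<1/2$ there is $q_0$ such that the following holds with probability at least $1-(1/2+o(1))^n$. All maximal minors of $R$ are nonzero, and each prime power $q>q_0$ divides fewer than $\eps n$ coordinates of the primitive vector $u\in\Z^n$, unique up to sign, with $R^{\mathsf T}u=0$.
\end{lemma}

\begin{proof}
Tikhomirov~\cite{Tik} proved that a uniform sign matrix of order $N$ is singular with probability $(1/2+o(1))^N$. This gives the assertion about minors, which we now assume. Take $q_0$ from Lemma~\ref{lem:order}(1) with $\kappa=16^{-1/\eps}$.

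Suppose that $q=p^j>q_0$ divides $u_i$ for all $i$ in a set $Z$ of size $\lceil\eps n\rceil$. Delete the columns indexed by $Z$ from $R^{\mathsf T}$. The resulting matrix $Y$ has $n-1$ rows and $d=n-|Z|$ linearly independent columns. The point $(u_i/q)_{i\notin Z}$ lies in $\ker_\T Y$, and it has order $q$ because $u$ is primitive. Among the nonsingular $d\times d$ submatrices of $Y$, choose $A$ with the least power of $p$ in its determinant. By Cramer's rule, each row of $Y$, multiplied by a suitable integer coprime to $p$, is an integer combination of the rows of $A$. Thus $\ker_\T A$ has elements of order $q$, and \emph{all} of them lie in $\ker_\T Y$.

There are at most $4^n$ choices of $Z$ and of the row indices of $A$. Fix them and condition on $A$. At most $\log_2|\det A|\le n^2$ prime powers $q>q_0$ are orders of elements of $\ker_\T A$. For each of them, select one such element using $A$ alone. The other $|Z|-1$ rows of $Y$ all annihilate it with probability at most $\kappa^{\eps n-1}$. The total is at most $4^nn^2\kappa^{\eps n-1}=O_\eps(n^24^{-n})$.
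\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:torsion}]
Fix $0<\eps<b/2$ and put $H=2^{(b-2\eps)n}$. At a cost of $(1/2+o(1))^n$ in probability, assume that $R$ satisfies the conclusion of Lemma~\ref{lem:normal} and that each of its $n$ maximal square submatrices satisfies that of Theorem~\ref{thm:torus}. Then $\ker_\T R$ is finite. Suppose it has an element of order $q\ge2^{bn}$.

\smallskip
\emph{Step 1. Choice of a row.}
Summing over prime powers gives
\[
\frac1n\sum_{i=1}^n\log\gcd(q,u_i)=\sum_{p^j\mid q}\frac{|\{i:p^j\mid u_i\}|}n\log p\le\eps\log q+O_\eps(1).
\]
Hence $q/\gcd(q,u_i)\ge H$ for some $i$. Let $X_i$ be row $i$ of $R$, and let $A$ consist of the other rows. By a rule depending only on $A$, choose $x_A\in\ker_\T A$ of maximal order $m$. Every order in a finite abelian group divides the maximal one, so $q\mid m$.

Since $u_iX_i$ is an integer combination of the rows of $A$, the row $X_i$ annihilates $u_ix_A$. This point has order $m/\gcd(m,u_i)\ge q/\gcd(q,u_i)\ge H$. An integer that is at least $H$ has either a prime factor at least $H$ or a divisor in $[H,H^2]$. Let $\mathcal D(A)$ be the set of divisors $d\ge H$ of $m$ that are prime or at most $H^2$. A cyclic group has one subgroup of each possible order, so we have shown that
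\begin{equation}\label{eq:annihilate}
X_i\cdot\bigl((m/d)x_A\bigr)=0\quad\text{for some }d\in\mathcal D(A).
\end{equation}

\smallskip
\emph{Step 2. The union bound.}
Since $m\le|\det A|\le n^{n/2}\le n!$, the integer $m$ has at most $n$ distinct prime factors. For every fixed $0<\theta<1$, the number of its divisors up to $H^2\le4^n$ is at most
\[
4^{\theta n}\sum_{d\mid m}d^{-\theta}\le4^{\theta n}\prod_{p\mid m}(1-p^{-\theta})^{-1}\le4^{\theta n}\exp(C_\theta n^{1-\theta}).
\]
Therefore $|\mathcal D(A)|\le2^{o(n)}$, uniformly in $A$. The point $(m/d)x_A$ has order $d\ge H$, so Lemma~\ref{lem:order}(2) bounds its concentration $\rho$ by $2^{o(n)}/H$.

Now fix $i$ and condition only on $A$, which we may take to be nonsingular and to satisfy the conclusion of Theorem~\ref{thm:torus}. The row $X_i$ remains uniform, so~\eqref{eq:annihilate} has conditional probability at most $2^{o(n)}/H$. Sum over $i$ and let $\eps$ tend to zero.
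\end{proof}

\subsubsection{Completion of the proof}
Appending vectors preserves the event in Theorem~\ref{thm:long}, so let $r=n-1$. By Lemma~\ref{lem:normal}, we need only consider matrices $R$ of rank $n-1$.

\smallskip
\emph{Step 1. Length at most $\sqrt n$.}
The coefficients of a sign vector of length $k$ are determined by the $k$ columns involved, by $k$ rows on which these columns are independent, and by the $k$ signs that the vector takes in those rows. Each other row must satisfy the event in~\eqref{eq:lo}. Thus the lengths $8\le k\le\sqrt n$ contribute at most
\[
\sum_{8\le k\le\sqrt n}\binom nk^22^k\Bigl(\frac{63}{128}\Bigr)^{n-k}=O(2^{-n}).
\]

\smallskip
\emph{Step 2. Small coefficients.}
Call a sign vector $v$ in the span \emph{long} if its length exceeds $\sqrt n$. Its \emph{height} is $\max_i|a_i|$, where $a\in\Z^n$ is a primitive null vector of $(R,v)$. Fix $0<\eps<1/2$ and put $H=2^{(1-2\eps)n}$.

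Let $M=(R,v_n)$, with $v_n$ a further independent uniform column. Suppose $Ma=0$, where $a\in\Z^n$ has more than $\sqrt n$ nonzero coordinates. The point $x=\sqrt2\,a\bmod1$ lies in $\ker_\T M$ and satisfies $\rho(x)=\PP\{X\cdot a=0\}$. Every $tx$ with $t\ge1$ has the same support as $a$. Outside the exceptional event of Theorem~\ref{thm:torus}, it follows that $\PP\{X\cdot a=0\}<2^{-(1-\eps)n}$. By a union bound, the probability that $M$ has such a null vector with $\max|a_i|<H$ is at most
\[
n^{-cn}+(3H)^n2^{-(1-\eps)n^2}=n^{-cn}+3^n2^{-\eps n^2}=O_\eps(4^{-n}).
\]
Given $R$, the column $v_n$ equals any prescribed sign vector with probability $2^{-n}$. So the span of $R$ contains a long vector of height less than $H$ with probability $O_\eps(2^{-n})$.

\smallskip
\emph{Step 3. Large coefficients.}
This step adapts the weighting argument of~\cite[Proposition~1]{Xie}. Let $\mathcal R$ be the set of $R$ of rank $n-1$ whose span contains long vectors, all of height at least $H$. The span contains at most $K=\sum_{k\le\sqrt n}\binom nk2^k=2^{o(n)}$ sign vectors that are not long. Hence, for $R\in\mathcal R$, at least a fraction $1/(K+1)$ of the sign vectors in the span have height at least $H$.

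For an $n\times n$ sign matrix $M$ of rank $n-1$, let $a(M)$ be a primitive null vector, and let $\nu(M)$ be the number of sign vectors in the column span. Permuting the columns preserves $\nu(M)$ and permutes the numbers $|a_i(M)|$. Therefore
\begin{equation}\label{eq:weights}
\frac{|\mathcal R|}{K+1}\le\sum_{M:\ \max_i|a_i(M)|\ge H}\frac1{\nu(M)}\le n\sum_{M:\ |a_n(M)|\ge H}\frac1{\nu(M)}.
\end{equation}
Consider a matrix $M=(R,v)$ in the last sum. Since $a_n\ne0$, the matrices $M$ and $R$ have the same column span, so the terms with a given $R$ add up to at most $1$. Moreover, $x=(a_1,\ldots,a_{n-1})/a_n$ satisfies $Rx=-v$. It thus defines an element of $\ker_\T R$, whose order is $|a_n|\ge H$ because $a$ is primitive. Dividing~\eqref{eq:weights} by $2^{n(n-1)}$ and applying Proposition~\ref{prop:torsion}, we obtain
\[
\PP\{R\in\mathcal R\}\le n(K+1)\,\PP\{\ker_\T R\text{ has an element of order at least }H\}\le2^{-(1-2\eps)n+o(n)}.
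\]
The three steps cover all lengths at least $8$. Since $\eps$ is arbitrary, Theorem~\ref{thm:long} follows.\qed

\end{document}
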